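\documentclass[journal,letterpaper,final,onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\F{\mathbb{F}}
\title{Doubly transitive codes and the finite-length limit\\ of arbitrary discrete memoryless channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Codes built from the polar transform achieve the capacity of arbitrary discrete memoryless channels. It is shown here that, under maximum-likelihood decoding, such codes can also match the first three terms of the random-coding expansion of the code size. On nonsingular channels, which include all channels with positive transition probabilities and positive capacity, this leaves a bounded number of bits between them and the best code of the same length and error probability. The result holds for every doubly transitive linear code of constant rate, including Reed--Muller, extended BCH and extended quadratic residue codes, once the code is interleaved and followed by a symbol map of length $O(\log^2 n)$. The proof rests on an isoperimetric inequality for doubly transitive codes, obtained by a card-shuffling argument. The symbol map may be random or fixed. With the polar transform, a fixed map of length $O(\log n)$ suffices, and the whole code is constructed deterministically in polynomial time. No efficient decoder is obtained.
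\end{abstract}
\begin{IEEEkeywords}
Channel dispersion, doubly transitive codes, finite block-length, polar codes, Reed--Muller codes.
\end{IEEEkeywords}

\section{Finite-length performance}
\label{sec:review}

Polar codes were introduced in~\cite{Arikan} for binary input channels. \c Sa\c so\u glu, Telatar and Ar{\i}kan~\cite{STA} carried them over to all discrete memoryless channels (DMCs), using a symbol map to reach the true capacity. At block-length $n$ the gap to capacity of these codes closes more slowly than the $n^{-1/2}$ of random codes~\cite{HAU}. Large kernels reduce it to $n^{-1/2+\alpha}$ for any $\alpha>0$ \cite{GRY,WD}, which is still a loss of more than $\sqrt n$ bits per block.

Selecting the rows of the polar transform by their weight gives the Reed--Muller codes. They are \emph{doubly transitive}: any ordered pair of distinct coordinates is taken to any other by an automorphism of the code. (An automorphism may also scale the coordinates.) This symmetry alone yields capacity on erasure channels~\cite{KKMPSU}. Reed--Muller codes achieve capacity on all binary symmetric-output channels~\cite{RP,AS} and, after random scrambling, the symmetric capacity of finite-state channels~\cite{PKCR}. Their error probability has an almost optimally narrow transition~\cite{HKOPU}, and optimal scaling on the erasure channel was recently obtained in~\cite{RMBEC}.

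We ask how close symmetric codes can come to the \emph{best} code on an arbitrary DMC. We will see that, with a short symbol map, the loss is $O(1)$ bits. We first recall what the best code achieves.

Fix a channel $W\colon\cX\to\cY$ and an input distribution $P$, and discard letters of zero probability. Logarithms are natural. Let
$$
\imath(x,y)=\ln\frac{W(y|x)}{\sum_{x'}P(x')W(y|x')},
$$
extended additively to strings, and let $I$ and $V$ be the mean and the variance of $\imath(X,Y)$. We assume $V>0$, so that also $I>0$. Call $(P,W)$ \emph{nonsingular} if $W(y|x)>W(y|x')>0$ for some $x,x',y$. Set $\theta=1/2$ in this case and $\theta=0$ otherwise.

Let $K^*(n,\epsilon)$ be the largest size of a code of length $n$ with average error probability at most $\epsilon$. Let $C$ be the capacity and $\Phi$ the normal distribution function. Let $V_\epsilon$ be the least value of $V$ over capacity-achieving $P$ if $\epsilon<1/2$, and the greatest otherwise.

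\begin{proposition}[\cite{TT}]
\label{prop:converse}
If $0<\epsilon<1$ and $V_\epsilon>0$, then
\begin{equation}
\label{eq:converse}
\ln K^*(n,\epsilon)\le nC+\sqrt{nV_\epsilon}\,\Phi^{-1}(\epsilon)+\tfrac12\ln n+O(1).
\end{equation}
\end{proposition}

The first two terms go back to Strassen~\cite{Strassen}. In the nonsingular case, codes with independently drawn codewords attain all three~\cite{PPV,Pol}. The bound we will prove, for structured codes of size $K$ under maximum-likelihood decoding, is
\begin{equation}
\label{eq:goal}
P_e\le\Phi\Bigl(\frac{\ln K-nI-\theta\ln n}{\sqrt{nV}}\Bigr)+\frac{A}{\sqrt n},
\end{equation}
where $A$ depends only on $(P,W)$. It allows error probability $\epsilon$ at
\begin{equation}
\label{eq:size}
\ln K=nI+\sqrt{nV}\,\Phi^{-1}(\epsilon)+\theta\ln n-O(1).
\end{equation}
This meets~\eqref{eq:converse} whenever a nonsingular $P$ attains $C$ and $V_\epsilon$.

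Our codes are concatenated codes in the sense of~\cite{Forney}. Let $\cC$ be a linear code of length $M$, dimension $k$ and rate $R=k/M$ over a finite field $\F$. Interleaving $d$ of its codewords gives an \emph{outer word} $c\in\cS^M$, where $\cS=\F^d$ has $q$ elements. Divide the $n$ channel uses into $M$ blocks of lengths $b_i\in\{b,b+1\}$, where $b=\lfloor n/M\rfloor$. Block $i$ has a \emph{symbol map}
$$
f_i\colon\cS\times\{1,\dots,J\}\to\cX^{b_i}.
$$
The maps may be random, in which case they are independent and known to the receiver, and $P_e$ is averaged over them. A message consists of an outer word $c$ and indices $j_1,\dots,j_M$, and block $i$ carries $f_i(c_i,j_i)$. Thus $K=q^kJ^M$. When $J=1$ the outer code carries the entire message.

It was noted in~\cite{STA} that channels whose inputs are equidistant polarize without randomization. We need a finer property of this kind. Let $X'$ be drawn from the posterior of $X$ given $Y$, so that
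\begin{equation}
\label{eq:triple}
\Pr(X=x,Y=y,X'=x')=P(x)P(x')W(y|x)e^{\imath(x',y)}.
\end{equation}
Let $\pi_b$ be the law of the sum of $b$ independent copies of $\bigl(\imath(X,Y),\imath(X',Y)\bigr)$. Given $s,s'\in\cS$, let $j$ be uniform and let $Y_i$ be the channel output for the input $f_i(s,j)$. Write $\imath=\imath(f_i(s,j),Y_i)$ and $\imath'_{j'}=\imath(f_i(s',j'),Y_i)$, and define a measure on $\mathbb R^2$ by
\begin{equation}
\label{eq:m}
m_i^{s,s'}(B)=\frac1J\,E\sum_{j'\colon(s',j')\ne(s,j)}e^{\imath'_{j'}}\,\mathbf 1\{(\imath,\imath'_{j'})\in B\}.
\end{equation}
Finally, let $\cC_Z$ be the subcode of $\cC$ supported in the coordinate set $Z$, and put
$$
\ell(z)=\ln(eM/z),\qquad \eta=M^{-4},\qquad D=3L+I+1,
$$
where $L$ is the difference between the largest and smallest values that $\imath(X,Y)$ takes. The next lemma separates what is required of the code from what is required of the maps.

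\begin{lemma}
\label{lem:main}
Suppose that the following hold for some $\gamma>0$.
\begin{itemize}
\item[(c)] For every $Z$ with $z:=\min\{|Z|,M-|Z|\}\ge1$,
$$\dim\cC_Z\le R|Z|-\gamma z\sqrt{\ell(z)}.$$
\item[(f.1)] For all $i$ and $s$, the law of $\imath$ is within total variation $\eta$ of the first marginal of $\pi_{b_i}$.
\item[(f.2)] For all $i$, $s$, $s'$ and $B$, $m_i^{s,s'}(B)\le\pi_{b_i}(B)+\eta$.
\item[(p.1)] $64\ell(1)\le b\le M$.
\item[(p.2)] $|\ln K-nI|\le M\sqrt b$.
\item[(p.3)] $\gamma\ln q\ge(D+1)\sqrt b$.
\end{itemize}
Then \eqref{eq:goal} holds, with ties counted as errors.
\end{lemma}

\begin{proof}
We will repeatedly use that $\binom Mz\le e^{z\ell(z)}$, that $z\ell(z)\ge\ln M$, and, from (p.1), that $\sqrt{b\ell(z)}\ge8\ell(z)$ and $n\le2M^2$. Fix the transmitted outer word $c$ and let the indices be uniform. The blocks are then independent. Put
$$
\imath_i=\imath(f_i(c_i,j_i),Y_i),\qquad
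\lambda=\frac{\ln K}{M}=R\ln q+\ln J,\qquad
\tau=\ln K-\theta\ln n,
$$
and consider the events
\begin{align*}
G_1&=\Bigl\{\sum\nolimits_i\imath_i\ge\tau\Bigr\},\\
G_2&=\Bigl\{\Bigl|\sum\nolimits_{i\in Z}(\imath_i-\lambda)\Bigr|\le D|Z|\sqrt{b\ell(|Z|)}\text{ whenever }1\le|Z|\le M/2\Bigr\},\\
G_3&=\bigl\{\imath(f_i(c_i,j'),Y_i)<\lambda-D\sqrt{b\ell(1)}\text{ for all $i$ and all }j'\ne j_i\bigr\}.
\end{align*}

By (f.1), at a cost of $M\eta$ in probability we may treat each $\imath_i$ as a sum of $b_i$ independent copies of $\imath(X,Y)$. The Berry--Esseen theorem then bounds $\Pr(G_1^c)$ by the first term of~\eqref{eq:goal} plus $O(n^{-1/2})$.

By (p.2), $|\lambda-b_iI|\le(1+I)\sqrt b$. So if a set of size $z$ violates $G_2$, a sum of at most $2bz$ copies of $\imath(X,Y)$ deviates from its mean by more than $3Lz\sqrt{b\ell(z)}$. By Hoeffding's inequality this has probability at most $2e^{-9z\ell(z)}$. Hence $\Pr(G_2^c)\le M^{-7}+M\eta$.

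Condition (c) with $|Z|=1$ gives $R\ge\gamma\sqrt{\ell(1)}$. Therefore (f.2) with $s'=s$, together with (p.3), yields
$$
\Pr(G_3^c)\le 2MJe^{-\lambda+D\sqrt{b\ell(1)}}=2Mq^{-R}e^{D\sqrt{b\ell(1)}}\le2Me^{-\sqrt{b\ell(1)}}\le2M^{-7}.
$$

On $G_2\cap G_3$, changing the index of a block without changing its symbol strictly lowers the likelihood. So if some other message is at least as likely as the transmitted one, there is such a message whose outer word $c'$ differs from $c$ on a nonempty set $Z$ and whose indices are correct outside $Z$. Call it a \emph{competitor on $Z$}. We bound the expected number of competitors on the event $G_1\cap G_2$.

Suppose first that $Z$ is a proper subset, and let $z$ be as in (c). Applying $G_2$ to $Z$ or to its complement, we get
$$
\sum_{i\in Z}\imath_i\ge t_Z:=\lambda|Z|-Dz\sqrt{b\ell(z)}-\theta\ln n .
$$
For a given $c'$, by~\eqref{eq:m} and (f.2), the expected number of index choices on $Z$ whose information densities sum to at least $t_Z$ is at most $J^{|Z|}e^{-t_Z}(1+\eta)^M\le2J^{|Z|}e^{-t_Z}$. There are at most $q^{\dim\cC_Z}$ choices of $c'$. By (c) and (p.3), the contribution of $Z$ is at most
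$$
2\sqrt n\,\exp\bigl(Dz\sqrt{b\ell(z)}-\gamma z\sqrt{\ell(z)}\ln q\bigr)
\le2\sqrt n\,e^{-z\sqrt{b\ell(z)}}\le2\sqrt n\,e^{-8z\ell(z)}.
$$
The sum over all proper $Z$ is at most $2\sqrt n\,M^{-6}=O(1/n)$.

Suppose next that $Z$ contains every coordinate. Define $\varphi(u,u')=e^{-u'}\mathbf 1\{u'\ge u\ge\tau\}$, so that $\varphi\le e^{-\tau}$. For a given $c'$, the expected number of competitors on $G_1$ is $J^M$ times the integral of $\varphi$ against the convolution of the measures $m_i^{c_i,c_i'}$. By (f.2), each of these is at most $\pi_{b_i}$ plus a measure of mass $\eta$. The total contribution is therefore at most
\begin{equation}
\label{eq:full}
K\int\varphi\,d\pi_n+Ke^{-\tau}\bigl((1+\eta)^M-1\bigr).
\end{equation}
As $Ke^{-\tau}=n^\theta$, the second term is $O(n^{-1/2})$.

In the nonsingular case the support of $\pi_1$ contains three points $(a,a)$, $(a,a')$, $(a',a)$ with $a\ne a'$. Condition on which of the $n$ summands fall among these three points and on the values of the others. Except with exponentially small probability, the three counts are then trinomial with $\Omega(n)$ trials, so each count vector has probability $O(1/n)$. Since the points are not collinear, only $O(1)$ count vectors put the sum in a given unit square. Thus every unit square has $\pi_n$-measure $O(1/n)$, and
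$$
\int\varphi\,d\pi_n\le O(1/n)\sum_{v\ge0}(v+1)e^{-\tau-v}=O(e^{-\tau}/n).
$$
In the singular case we use two values of the second coordinate, which exist because $V>0$. The same argument with a binomial count gives $O(e^{-\tau}/\sqrt n)$. In both cases~\eqref{eq:full} is $O(n^{-1/2})$.
\end{proof}

\section{Doubly transitive codes for arbitrary channels}
\label{sec:main}

We now verify the hypotheses of Lemma~\ref{lem:main}, beginning with (c). This condition is a statement about generalized Hamming weights~\cite{Wei}. It is immediate for MDS codes, which need large fields. Transitivity gives only $\dim\cC_Z\le R|Z|$. Double transitivity provides a margin over any field.

\begin{theorem}
\label{thm:iso}
Let $\cC$ be a doubly transitive linear code with $4\le k\le M-4$. For every $Z$ with $z=\min\{|Z|,M-|Z|\}\ge1$,
$$
\dim\cC_Z\le R|Z|-\frac{R^2(1-R)^2}{240\ln M}\,z\,\ell(z).
$$
In particular, (c) holds with $\gamma=R^2(1-R)^2/(240\ln M)$.
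\end{theorem}

The idea is that a set of low rank lets us shuffle the coordinates while hardly changing the first information set, whereas repeated shuffling forgets the initial order. The way we detect forgetting is borrowed from the analysis of the inverse riffle shuffle in~\cite{AD}.

\begin{proof}
Let $\rho(S)$ be the rank of the columns of a generator matrix indexed by $S$. Fix $S$ with $s:=|S|/M\in[1/M,1/2]$, and put $\mu=\rho(S)-R|S|$. We will show that
\begin{equation}
\label{eq:rank}
\mu\ge\frac{R^2(1-R)}{96\ln M}\,|S|\ln\frac1s .
\end{equation}

An ordering of the coordinates determines a basis $B$, made of the columns that are not in the span of their predecessors. Move a set $S'$ to the front, keeping the relative order inside $S'$ and inside its complement, and let $B'$ be the new basis. Members of $S'$ only lose predecessors, and the other coordinates only gain them. Hence $B\cap S'\subset B'$ and $B'\setminus S'\subset B$. Since $|B'\cap S'|=\rho(S')$,
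\begin{equation}
\label{eq:move}
|B'\setminus B|=\rho(S')-|B\cap S'|.
\end{equation}

Start from a uniformly random ordering, with basis $B_0$. Draw independent uniform automorphisms $\sigma_1,\dots,\sigma_t$, and move $\sigma_1S,\dots,\sigma_tS$ to the front in turn, obtaining bases $B_1,\dots,B_t$. By transitivity $E|B_{u-1}\cap\sigma_uS|=R|S|$. So~\eqref{eq:move} gives
\begin{equation}
\label{eq:slow}
E|B_t\setminus B_0|\le t\mu .
\end{equation}

The \emph{pattern} of a coordinate $x$ is the set of $u$ for which $x\in\sigma_uS$. Call $x$ \emph{isolated} if no other coordinate has the same pattern. The final order of two coordinates with different patterns is decided by the last move that separates them. Thus the event that $x$ is isolated and belongs to $B_t$ is determined by $\sigma_1,\dots,\sigma_t$. It is therefore independent of the event $x\notin B_0$, which has probability $1-R$ by transitivity. As $|B_t|=k$,
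\begin{equation}
\label{eq:fast}
E|B_t\setminus B_0|\ge(1-R)\Bigl(k-\sum_x\Pr(x\text{ is not isolated})\Bigr).
\end{equation}

Now choose
$$
h=\Bigl\lceil\frac{2\ln M}{\ln(1/s)}\Bigr\rceil,\qquad t=\Bigl\lceil\frac{8h}{Rs}\Bigr\rceil,
$$
so that $2\le h\le3\ln M/\ln(1/s)$ and $t\le16h/(Rs)$. The size of the pattern of $x$ is binomial with mean $ts\ge8h/R$. By Chebyshev's inequality it is less than $h$ with probability at most $4/(ts)\le R/4$. By double transitivity, for $y\ne x$,
$$
\Pr(y\in\sigma_uS\mid x\in\sigma_uS)=\frac{|S|-1}{M-1}\le s .
$$
So, given a pattern of size at least $h$, some other coordinate shares it with probability at most $Ms^h\le1/M\le R/4$. The sum in~\eqref{eq:fast} is thus at most $k/2$. Comparing with~\eqref{eq:slow} gives $t\mu\ge R(1-R)M/2$, and~\eqref{eq:rank} follows.

If $|Z|\ge M/2$, apply~\eqref{eq:rank} to the complement of $Z$ and use $\dim\cC_Z=k-\rho(Z^c)$. If $|Z|\le M/2$, apply it to the dual code, which is also doubly transitive and in which $Z$ has rank $|Z|-\dim\cC_Z$. The theorem follows because $\ell(z)\le\frac52\ln(M/z)$.
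\end{proof}

For the polar transform the margin is larger.

\begin{proposition}
\label{prop:rm}
For each $R_0\in(0,1/2)$ there is an $a>0$ such that, for all large $m$, every binary Reed--Muller code of length $M=2^m$ and rate in $[R_0,1-R_0]$ satisfies (c) with $\gamma=a/\sqrt m$.
\end{proposition}

The proof is deferred to the Appendix.

In the rest of this section we fix $P$, $W$, $\F$ and $R_0$. Given a constant $\kappa$, call the pair $(\cC,n)$ \emph{admissible} if $\cC$ is doubly transitive, $R_0\le R\le1-R_0$, and
$$
\kappa\ln^2M\le b\le M .
$$
For binary Reed--Muller codes we ask only that $\kappa\ln M\le b\le M$. By Theorem~\ref{thm:iso} and Proposition~\ref{prop:rm}, a large enough $\kappa$ ensures (c) and (p.1), and makes $\gamma\sqrt b$ exceed any prescribed constant.

\subsection{Special case: Random symbol maps}

We first let the outer code carry the whole message. Random inner codes were combined with Reed--Solomon outer codes by Thommesen~\cite{Thommesen}. Our maps combine two devices used in~\cite{STA}: a random field multiplier, and Gallager's mapping~\cite[p.~208]{Gallager}.

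Let $\F'$ be a finite field and let $g\colon\F'\to\cX^{b_i}$ send at most $\lceil|\F'|P^{b_i}(x)\rceil$ elements to each string $x$. For $\xi>0$ and $U$ uniform on $\F'$,
\begin{equation}
\label{eq:gallager}
\Pr(g(U)=x)\le(1+\xi)P^{b_i}(x)\quad\text{for all }x,
\qquad\text{provided that }|\F'|\ge\xi^{-1}(\min P)^{-b_i}.
\end{equation}
Take $\xi=\eta/3$ and $|\F'|\ge q$, regard $\cS$ as a subset of $\F'$, and set $J=1$ and
\begin{equation}
\label{eq:random}
f_i(s)=g(U_is+U_i'),
\end{equation}
where the $U_i$ and $U_i'$ are independent and uniform on $\F'$.

\begin{theorem}
\label{thm:random}
There is a $\kappa$ such that for every admissible $(\cC,n)$, and every depth $d$ for which $K=q^k$ satisfies $|\ln K-nI|\le M\sqrt b$, the code defined by~\eqref{eq:random} obeys~\eqref{eq:goal}.
\end{theorem}

\begin{proof}
For $s\ne s'$ the strings $f_i(s)$ and $f_i(s')$ are independent, and each obeys~\eqref{eq:gallager}. This gives (f.1). By~\eqref{eq:triple} it also gives $m_i^{s,s'}\le(1+\eta)\pi_{b_i}$. For $s=s'$ the sum in~\eqref{eq:m} is empty. So (f.2) holds. Finally $\ln q\ge(\ln K)/M\ge bI/2$ for large $b$, so (p.3) holds once $\gamma\sqrt b\ge2(D+1)/I$.
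\end{proof}

The length $n$ can be varied in unit steps, and the range allowed by (p.2) is much wider than $\sqrt n$. So for each fixed $\epsilon$ we can choose $n$ to obtain~\eqref{eq:size}.

\subsection{Fixed symbol maps}

Searching for good multipliers in~\eqref{eq:random} would take exponential time, since different blocks use different ones. But (f.1) and (f.2) involve only one block at a time, and they include an average over the index $j$. We therefore let part of the message do the work of the randomness.

In statements about running time, the real parameters of the channel and of $P$ are assumed to be given to $O(b)$ digits.

\begin{proposition}
\label{prop:map}
There are $\delta_0>0$ and $b_0$, depending only on $(P,W)$, with the following property. If
$$
b_i\ge b_0\ln M,\qquad \ln q\le\delta_0b_i,\qquad 0.9\,b_iI\le\ln J\le2b_iI,
$$
then a map $f_i$ satisfying (f.1) and (f.2) can be found deterministically in time $e^{O(b_i)}$.
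\end{proposition}

This too is proved in the Appendix. Put $\delta=\frac12\min\{\delta_0,I/20\}$.

\begin{theorem}
\label{thm:fixed}
There is a $\kappa$ such that the following holds for every admissible $(\cC,n)$. Let $d=\lceil\delta b/\ln|\F|\rceil$, and let $J$ be any integer for which $K=q^kJ^M$ satisfies $|\ln K-nI|\le M\sqrt b$. Then two symbol maps, one for each block length, can be found deterministically in time $e^{O(b)}$ such that the resulting code obeys~\eqref{eq:goal}.
\end{theorem}

\begin{proof}
For large $b$ we have $\delta b\le\ln q\le2\delta b$. Since $\ln J=(\ln K)/M-R\ln q$,
$$
0.95\,bI-\sqrt b\le\ln J\le(b+1)I+\sqrt b .
$$
So Proposition~\ref{prop:map} applies to both block lengths and supplies (f.1) and (f.2). Condition (p.3) holds once $\gamma\sqrt b\ge(D+1)/\delta$.
\end{proof}

\begin{corollary}
\label{cor:explicit}
Fix $(P,W)$ and $\epsilon\in(0,1)$. For all large $n$, a code of length $n$, error probability at most $\epsilon$ and size~\eqref{eq:size} can be constructed deterministically in time polynomial in $n$. Its encoder uses $O(n\log n)$ binary additions and $O(n/\log n)$ table look-ups. If $P$ is nonsingular and attains $C$ and $V_\epsilon$, then
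$$
\ln K\ge\ln K^*(n,\epsilon)-O(1).
$$
\end{corollary}

\begin{proof}
Choose $M=2^m$ with $\kappa\ln n\le b\le2\kappa\ln n+2$, and let $\cC$ be the Reed--Muller code of order $\lfloor m/2\rfloor$. Take the constant in~\eqref{eq:size} large enough that~\eqref{eq:goal} is at most $\epsilon$. Let $J$ be the largest integer for which $\ln(q^kJ^M)$ does not exceed this target. Since $J\ge e^{0.9bI}\ge2M$ for large $\kappa$, rounding $J$ costs at most $M\ln(1+1/J)\le1$ in $\ln K$. Now apply Theorem~\ref{thm:fixed}, noting that $e^{O(b)}=n^{O(1)}$. The encoder performs $d=O(\log n)$ polar transforms of length $M$ and one look-up per block. The last claim follows from Proposition~\ref{prop:converse}.
\end{proof}

\section{Complementary Remarks}

\subsection{Transitivity is not enough}

The direct sum of two copies of a doubly transitive code is transitive. Used as $\cC$, it produces two separate codes on the two halves of the transmission. Suppose the halves have equal length and $\epsilon<1/2$. Each half must have error probability at most $\epsilon$, so Proposition~\ref{prop:converse} gives
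$$
\ln K\le nC+\sqrt{2nV_\epsilon}\,\Phi^{-1}(\epsilon)+O(\ln n).
$$
This falls short of~\eqref{eq:converse} by order $\sqrt n$, whatever the symbol maps. Some margin such as the one in (c) is therefore necessary.

\subsection{Dependence on the channel}

The random maps~\eqref{eq:random} depend only on $P$. The search in the Appendix also tests only conditions on types, which do not mention $W$. The channel enters the construction through the choice of $P$ and of the numbers $b$, $d$ and $J$. In particular, no reliabilities of synthetic channels need to be computed.

\subsection{What remains open}

These results fall short of a complete answer in two respects. First, they concern maximum-likelihood decoding, and we do not know an efficient decoder that attains~\eqref{eq:size}. Second, the symbol map is essential to the proof. In Theorem~\ref{thm:random} it is random, and in Theorem~\ref{thm:fixed} its indices carry most of the message. Nothing here shows that an unmodified Reed--Muller or BCH code attains~\eqref{eq:size} on, say, the binary symmetric channel.

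\appendix

\subsection{Proof of Proposition~\ref{prop:rm}}

We have $\dim\cC_Z=k-|Z^c|+\dim(\cC^\perp)_{Z^c}$, and $\cC^\perp$ is a Reed--Muller code of rate $1-R$. It therefore suffices to treat $|Z|=z\le M/2$. Let $r$ be the order of $\cC$, and put $\zeta=z/M$.

We begin with the usual reduction to monomials (cf.~\cite{Wei}). Identify multilinear monomials with subsets of $\{1,\dots,m\}$, ordered by size and then lexicographically. The words of $\cC_Z$ have exactly $\dim\cC_Z$ distinct leading monomials, each of size at most $r$. If such a word has leading monomial $S$, and $S'$ is disjoint from $S$, then its product with the monomial $S'$ is supported in $Z$ and has leading monomial $S\cup S'$. The functions supported in $Z$ form a space of dimension $z$. So the leading monomials of $\cC_Z$ generate an up-set of at most $z$ members. Enlarge it to an up-set $\cU$ of exactly $z$ members.

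Let $p_j$ be the density of $\cU$ among the sets of size $j$. Let $p^-$ and $p^+$ be its densities among the sets of size at most $r$ and greater than $r$. Then $\dim\cC_Z\le MRp^-$ and $\zeta=Rp^-+(1-R)p^+$, so
\begin{equation}
\label{eq:rm}
R|Z|-\dim\cC_Z\ge MR(1-R)(p^+-p^-).
\end{equation}
The $p_j$ are nondecreasing, so $p^-\le\min\{\zeta,p_r\}$ and $p^+\ge\max\{\zeta,p_r\}$. If $p_r\le\zeta/2$ or $p_r\ge3/4$, this gives $p^+-p^-\ge\zeta/2$.

Suppose then that $\zeta/2<p_r<3/4$. The Bollob\'as--Thomason inequality~\cite{BT} states that if a down-set has density $w_i$ among the sets of size $i$, then $w_i^{1/i}$ is nonincreasing. Applied to the complements of the members of $\cU$, it gives, for $j\ge r+\sqrt m$,
$$
p_j\ge p_r^{(m-j)/(m-r)}\ge p_r^{1-1/\sqrt m}\ge p_r+\frac{p_r\ln(1/p_r)}{\sqrt m}.
$$
By the central limit theorem, the sets of size at least $r+\sqrt m$ form a fraction of all sets that is bounded below in terms of $R_0$. By concavity, $p_r\ln(1/p_r)$ is at least a constant times $\zeta\ell(z)$. Hence $p^+-p^-\ge p^+-p_r$ is at least a constant times $\zeta\ell(z)/\sqrt m$.

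Since $1\le\ell(z)\le m+1$, in every case $p^+-p^-$ is at least a constant times $\zeta\sqrt{\ell(z)/m}$. Substituting in~\eqref{eq:rm} proves the proposition.

\subsection{Proof of Proposition~\ref{prop:map}}

Write $b$ for $b_i$ and $f$ for $f_i$, and put $T=(b+1)^{|\cX|^2}$, which bounds the number of joint types. Note that $\eta\ge e^{-4b/b_0}$. Let $\alpha(t)$ be the probability of the type $t$ under $P^b$, and $\beta(u)$ that of the joint type $u$ under $P^b\times P^b$. Call $u$ \emph{common} if $\beta(u)\ge J^{-3/2}$ and both of its marginal types $t$ have $\alpha(t)\ge J^{-1/2}$.

Let $\alpha_s(t)$ be the fraction of indices $j$ for which $f(s,j)$ has type $t$. Let $\beta_{ss'}(u)$ be $J^{-2}$ times the number of pairs $(j,j')$ with $(s,j)\ne(s',j')$ for which $(f(s,j),f(s',j'))$ has joint type $u$. We look for a map such that, for all $s$ and $s'$,
\begin{align}
\alpha_s(t)&\le\alpha(t)+\eta/T&&\text{for all }t,\label{eq:a}\\
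\beta_{ss'}(u)&\le8q^2T\beta(u)&&\text{for all }u,\label{eq:b}\\
\beta_{ss'}(u)&\le(1+\eta/2)\beta(u)&&\text{for all common }u.\label{eq:c}
\end{align}

\subsubsection{Finding the map}
Take $g$ as in~\eqref{eq:gallager} with $\xi=\eta/(16T)$ and $qJ\le|\F'|=e^{O(b)}$. Regard the pairs $(s,j)$ as distinct elements of $\F'$. Let $f$ be a uniformly random polynomial of degree at most three over $\F'$, followed by $g$. The strings $f(s,j)$ are then $4$-wise independent.

The mean of $\alpha_s(t)$ is at most $\alpha(t)+\xi$ and its variance is at most $1/J$. So an instance of~\eqref{eq:a} fails with probability at most $4T^2/(\eta^2J)$.

The mean of $\beta_{ss'}(u)$ is at most $(1+\eta/4)\beta(u)$. By Markov's inequality, the probability that any instance of~\eqref{eq:b} fails is at most $1/4$.

In the variance of $\beta_{ss'}(u)$, only pairs of terms that share a string contribute. At most $2J^2$ of them share both strings, and each contributes at most $2\beta(u)$. At most $4J^3$ share one string. Given a string of the required marginal type $t$, an independent string drawn from $P^b$ completes it to the joint type $u$ with probability $\beta(u)/\alpha(t)$. So for common $u$ each of these pairs contributes at most $2\beta(u)^2\sqrt J$. The variance is thus at most
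$$
J^{-4}\bigl(4J^2\beta(u)+8J^{7/2}\beta(u)^2\bigr)\le12\beta(u)^2/\sqrt J,
$$
and an instance of~\eqref{eq:c} fails with probability at most $192/(\eta^2\sqrt J)$.

The total probability of failure is at most $\frac14+200q^2T^3/(\eta^2\sqrt J)$. This is less than $1/2$ if $\delta_0\le I/10$ and $b_0$ is large. There are $e^{O(b)}$ polynomials, and each can be tested in time $e^{O(b)}$. The same estimates hold with slightly smaller tolerances in~\eqref{eq:a}--\eqref{eq:c}, so $O(b)$ digits of precision suffice for the test.

\subsubsection{Proof of (f.1)}
The law of $\imath$ given the input string depends only on the type of that string. By~\eqref{eq:a}, $\alpha_s$ and $\alpha$ are within total variation $\eta$.

\subsubsection{Proof of (f.2)}
For strings $(x,x')$ of joint type $u$, the measure
$$
\nu_u(B)=\sum_yW^b(y|x)\,e^{\imath(x',y)}\,\mathbf 1\{(\imath(x,y),\imath(x',y))\in B\}
$$
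depends only on $u$. By~\eqref{eq:m} and~\eqref{eq:triple},
$$
m_i^{s,s'}=\sum_u\beta_{ss'}(u)\nu_u,\qquad \pi_b=\sum_u\beta(u)\nu_u .
$$
Moreover, $\beta(u)\nu_u(\mathbb R^2)$ is the probability that $b$ independent copies of $(X,X')$ have joint type $u$. Let $\omega$ be the probability that this type is not common. Then~\eqref{eq:b} and~\eqref{eq:c} give
$$
m_i^{s,s'}(B)\le\pi_b(B)+\eta/2+8q^2T\omega .
$$

Both $X$ and $X'$ have law $P$, and $I(X;X')\le I$ by data processing. Consider the joint distributions whose divergence from $P\times P$ is less than $1.2I$ and whose marginals have divergence less than $0.4I$ from $P$. They form a neighborhood of the law of $(X,X')$. A type $u$ in this neighborhood has $\beta(u)\ge T^{-1}e^{-1.2bI}$, and its marginals have $\alpha(t)\ge T^{-1}e^{-0.4bI}$. As $J\ge e^{0.9bI}$, it is common when $b$ is large.

By Sanov's bound, therefore, $\omega\le Te^{-c_0b}$ for some $c_0>0$ depending only on $(P,W)$. With $\delta_0=\min\{I/10,c_0/4\}$ and $b_0$ large we have $8q^2T\omega\le\eta/2$, which proves (f.2).

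\end{document}
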